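\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\G}{\mathbb{G}_{\mathrm m}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Bounded volume and bounded length]{Hyperbolic $3$-manifolds of bounded volume and dilogarithm identities of bounded length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the trace field degree of every long Dehn filling, on any number of cusps, up to logarithmic factors. It follows that, for each $V\geq 2.03$, there are $d^{2+o(1)}$ hyperbolic $3$-manifolds of volume at most $V$ and trace field degree at most $d$. We also prove that the dilogarithm identities with $N$ terms form finitely many algebraic families, and we extend Jeon's finiteness theorem from hyperbolic manifolds to the whole Bloch group.
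\end{abstract}
\maketitle

\section{Introduction}

In \cite{J2}, Jeon completed the program of \cite{J1} by proving the following theorem.\footnote{Our hyperbolic $3$-manifolds are oriented, complete and of finite volume. We write $d(M)$ for the degree of the trace field of $M$, and we regard $\Qb$ as a subfield of $\C$.}

\begin{theorem}[Jeon]\label{jeon}
For any $V$ and $d$, the number $n(V,d)$ of hyperbolic $3$-manifolds $M$ with $\operatorname{vol}(M)\leq V$ and $d(M)\leq d$ is finite.
\end{theorem}

His proof adapts Habegger's theorem \cite{H2} to bound the heights of Dehn filling points. It leads to the question of how large the degree of a filling really is. For a slope $s=p/q$ in lowest terms, put $|s|=\max(|p|,|q|)$, and let $M(s)$ be the filling of $M$ along $s$. For one cusp there is the following answer.

\begin{theorem}[Garoufalidis--Jeon \cite{GJ}]
Assume Lehmer's conjecture. If $M$ has one cusp, then $d(M(s))/|s|$ lies between two positive constants depending only on $M$.
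\end{theorem}

With several cusps the answer must depend on the multiplicative relations among the holonomies $t_i$ of the core geodesics. Such relations do occur, for instance when two symmetric cusps are filled along the same slope. They have been studied under hypotheses on the number or the shapes of the cusps \cite{AJ,J3}. Our first theorem needs no such hypothesis, and it is unconditional.

\begin{theorem}\label{degree}
Let $M$ be a hyperbolic $3$-manifold with $k$ chosen cusps. There are a constant $C$ and a finite set $F\subset \mathrm{PGL}_2(\Q)$ with the following property. If $s=(s_1,\dots,s_k)$ and all $|s_i|\geq C$, then there is $I\subset\{1,\dots,k\}$ such that:
\begin{enumerate}
\item[(i)] The $t_i$ with $i\in I$ are multiplicatively independent. Each $t_j$ has a positive power in the group generated by those $t_i$, $i\in I$, for which $s_j\in Fs_i$.
\item[(ii)] With $\Pi=\prod_{i\in I}|s_i|$,
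\[
\frac{\Pi}{C(\log 3\Pi)^{C}}\leq d(M(s))\leq C\,\Pi .
\]
\end{enumerate}
\end{theorem}

No $t_j$ is a root of unity, so every $s_j$ lies in $Fs_i$ for some $i\in I$. Thus the degree is essentially the product of all the $|s_i|$, unless two slopes are related by one of finitely many matrices. A lower bound by $\max|s_i|$ would bound the number of fillings of degree at most $d$ only by about $d^{2k}$. The product gives the true exponent, which does not depend on the volume.

\begin{corollary}\label{count}
For every $V$ there is $C$ such that the following hold.
\begin{enumerate}
\item[(i)] $n(V,d)\leq Cd^2(\log 3d)^C$. If some manifold of volume at most $V$ has $k\geq1$ cusps, then $n(V,d)\geq C^{-1}d^2(\log d)^{k-1}$ for large $d$.
\item[(ii)] A number field $K\subset\C$ of degree $d$ is the trace field of at most $C(\log 3d)^C$ hyperbolic $3$-manifolds of volume at most $V$.
\end{enumerate}
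\end{corollary}

The lower bound applies as soon as $V\geq 2.03$, because of the figure-eight knot.\footnote{We do not remove the logarithmic losses. If Theorem \ref{AD}(i) below holds with $\kappa=0$, as conjectured in \cite{AD1}, our proof gives $d(M(s))\asymp\Pi$ and shows that the lower bound for $n(V,d)$, with $k$ maximal, is the exact order.}

Our second aim is to show that Theorem \ref{jeon} reflects a property of the dilogarithm which has nothing to do with manifolds. Let $\mathcal P$ be the $\Q$-vector space spanned by symbols $[z]$, $z\in\Qb\setminus\{0,1\}$, modulo the five-term relations. The Bloch group $\B$ is the kernel of
\[
\mathcal P\longrightarrow \textstyle\bigwedge^2(\Qb^*\otimes\Q),\qquad [z]\longmapsto z\wedge(1-z).
\]
The Bloch--Wigner dilogarithm defines a linear map $D:\mathcal P\to\R$. By theorems of Bloch, Borel and Suslin (see \cite{Bo,Su,Z}), the map
\begin{equation}\label{borel}
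\xi\longmapsto \big(D(\sigma\xi)\big)_{\sigma\in\operatorname{Gal}(\Qb/\Q)}\quad\text{is injective on }\B\otimes\R .
\end{equation}

By a \emph{dilogarithm identity} we mean a relation $\sum a_j[z_j]=0$ in $\mathcal P$. Some identities move in families, as functional equations. Others are isolated, like the evaluations at the golden ratio. Many of each kind are collected in \cite{K,Z}, and two-term identities over cubic fields are the subject of the recent paper \cite{HB}. A priori the identities with $N$ terms fill a countable union of varieties, since both the degrees of the $z_j$ and the multiplicative relations among the $z_j$ and $1-z_j$ are unbounded. We prove that the union is finite.

\begin{theorem}\label{closed}
For any $a_1,\dots,a_N\in\Q$, the set of $z\in(\Qb\setminus\{0,1\})^N$ with $\sum a_j[z_j]=0$ is Zariski closed.
\end{theorem}

So, with the coefficients fixed, there are finitely many functional equations and finitely many isolated identities from which all others are obtained by specialization. The same method gives analogues of the theorems of Northcott, Bogomolov and Mann. Let $\B_N$ be the set of elements of $\B$ which are sums of at most $N$ symbols.

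\begin{theorem}\label{bloch}
Fix $N$.
\begin{enumerate}
\item[(i)] For each $d$, only finitely many elements of $\B_N$ have at most $d$ Galois conjugates.
\item[(ii)] There is $\epsilon>0$ such that, for every nonzero $\xi\in\B_N$, the average of $|D|$ over the conjugates of $\xi$ is at least $\epsilon$.
\item[(iii)] For each $m$ there is $C$ such that any $m$ linearly dependent elements of $\B_N$ satisfy a nontrivial relation with integer coefficients of size at most $C$.
\end{enumerate}
\end{theorem}

A hyperbolic $3$-manifold has a Bloch invariant $\beta(M)\in\B$, defined over its trace field, with $D(\beta(M))=\operatorname{vol}(M)$ \cite{NY}. In bounded volume these invariants lie in a single $\B_N$. Since only finitely many manifolds share a volume, part (i) contains Theorem \ref{jeon}. We get more:

\begin{corollary}\label{invariant}
Among hyperbolic $3$-manifolds $M$ of volume at most $V$:
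\begin{enumerate}
\item[(i)] $d(M)$ is at most $C(V)$ times the number of conjugates of $\beta(M)$;
\item[(ii)] at most $C(V,m)$ have their Bloch invariants in any given $m$-dimensional subspace of $\B$.
\end{enumerate}
\end{corollary}

In particular the Bloch invariants of any infinite family of bounded volume span a space of infinite dimension. We make no claim about the rational independence of the volumes themselves, which is a transcendence problem.

The paper is organized as follows. Section \ref{key} contains three lemmas on Zariski dense sequences of algebraic points. The first is a bounded height theorem which replaces Habegger's and uses no hyperbolic geometry. Theorem \ref{degree} and its corollary are proved in Section \ref{sdeg}, and the remaining statements in Section \ref{sbloch}.

\section{Key Lemmas}\label{key}

Let $\mathcal T=\mathbb A^1\setminus\{0,1\}$. Throughout, $Y$ is a closed subvariety of $\mathcal T^N$ which is defined and irreducible over $\Q$. The components of $Y(\C)$ are then conjugate. A sequence $P_n\in Y(\Qb)$ is \emph{generic} if each proper closed $\Q$-subvariety contains $P_n$ for only finitely many $n$. Any sequence in $\mathcal T^N(\Qb)$ has a subsequence which is generic in some $Y$: take a minimal closed set containing infinitely many terms. We write $\mu_n$ for the uniform probability measure on the conjugates of $P_n$ in $Y(\C)$, and $h$ for the absolute logarithmic height. The height of a point is the sum of the heights of its coordinates.

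Let $W\subset \mathcal O(Y)^*\otimes\Q$ be the span of the $z_j$ and the $1-z_j$, and let $W_\R=W\otimes\R$. For $f\in W_\R$, we define $\log|f|$, $d\arg f$ and $d\log f$ by linearity. A place $v$ of $\Q(P_n)$ gives a functional $\ell_v(f)=\log|f(P_n)|_v$ on $W_\R$. Let $d_v$ be the local degree at $v$ divided by $[\Q(P_n):\Q]$. Then
\[
h_n(f)=\tfrac12\sum_v d_v|\ell_v(f)|
\]
is a seminorm on $W_\R$, equal to $h(f(P_n))$ when $f$ is a unit. We norm the dual space by letting $|\ell|$ be the largest of the $|\ell(z_j)|$ and $|\ell(1-z_j)|$.

For a subspace $U\subset W$, choose units $f_1,\dots,f_m$ forming a basis, and put $\pi_U=(f_1,\dots,f_m):Y\to\G^m$. Let $\td U$ be the dimension of the image. Finally, for $a\in\R^N$ put
\[
\xi_a(P)=\sum a_j[z_j(P)],\qquad D_a=\sum a_jD(z_j),\qquad \theta_a=\sum a_j\,z_j\wedge(1-z_j).
\]
Here $\theta_a\in\bigwedge^2W_\R$. For a subspace $A\subset\Q^N$, let $U(A)\subset W$ be the span of the contractions $\iota_\ell\theta_a$ with $a\in A$ and $\ell\in W^*$. It is the smallest subspace $U$ such that $\theta_a\in\bigwedge^2U$ for all $a\in A$.

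The first lemma is proved by a form of Runge's method. It exploits the fact behind the roots of unity at ideal points in \cite{CCGLS}: when $z$ degenerates, the tame symbol of $z\wedge(1-z)$ tends to $1$.

\begin{lemma}\label{runge}
Let $(P_n)$ be generic in $Y$, with $\xi_a(P_n)\in\B$ for all $a\in A$ and all $n$. Suppose that $U=U(A)$ satisfies $\td U=\dim Y$. Then $h(P_n)$ is bounded. Along a subsequence, $\mu_n$ converges weakly to a probability measure $\mu$ on $Y(\C)$, and
\begin{equation}\label{limit}
\lim_{n\to\infty} h_n(f)=\tfrac12\int\big|\log|f|\big|\,d\mu\qquad(f\in U_\R).
\end{equation}
\end{lemma}

\begin{proof}
Put $H_n=1+h(P_n)$, so that $\sum_vd_v|\ell_v|=O(H_n)$. Let $S_n(T)$ consist of the finite places of $\Q(P_n)$ with $\ell_v\neq0$ and the infinite places with $|\ell_v|\geq T$. We claim that
\begin{equation}\label{tail}
\lim_{T\to\infty}\limsup_{n\to\infty}\frac1{H_n}\sum_{v\in S_n(T)}d_v|\ell_v(f)|=0\qquad(f\in U).
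\end{equation}

Suppose this fails for $f$. Along a subsequence there are $T_n\to\infty$ such that the measures
\[
\frac1{H_n}\sum_{v\in S_n(T_n)}d_v|\ell_v|\,\delta_{\ell_v/|\ell_v|}
\]
on the unit sphere converge to a measure $\nu$ with $\int|\ell(f)|\,d\nu(\ell)>0$. We may also assume that $h_n/H_n$ converges to a seminorm $\|\cdot\|$ on $W_\R$. Fix $\ell\in\supp\nu$ with $\ell(f)\neq0$. Since $\ell(\iota_{\ell'}\theta_a)=-\ell'(\iota_\ell\theta_a)$, the definition of $U$ gives $a\in A$ with $\iota_\ell\theta_a\neq0$.

By hypothesis $\theta_a$ evaluates to zero at $P_n$. Hence so does $\iota_{\ell_v}\theta_a$, and $h_n(\iota_{\ell_v}\theta_a)=0$ for every place $v$. As $\ell$ is a limit of vectors $\ell_v/|\ell_v|$, we get
\begin{equation}\label{null}
\|\iota_\ell\theta_a\|=0 .
\end{equation}

The pair $(\ell_v(z_j),\ell_v(1-z_j))$ lies on one of the rays spanned by $(-1,0)$, $(0,-1)$, $(1,1)$ if $v$ is finite, and within a bounded distance of them if $v$ is infinite. So $(\ell(z_j),\ell(1-z_j))$ lies on one of these rays. For each $j$ for which it is nonzero, put
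\[
w_j=1-z_j,\qquad w_j=z_j,\qquad w_j=1-z_j^{-1}
\]
in the three respective cases. Let $G\subset\mathcal O(Y)^*$ be the group generated by these $w_j$. In each case $\iota_\ell(z_j\wedge(1-z_j))$ is a real multiple of $w_j$. Thus $\iota_\ell\theta_a$ lies in the real span of $G$.

In the three cases, $|w_j-1|$ is $|z_j|$, $|1-z_j|$ and $|z_j|^{-1}$. Let $S_n'$ be the set of $v\in S_n(T_n)$ with $\ell_v/|\ell_v|$ in a fixed small open neighborhood of $\ell$. There is then $c>0$ such that, for large $n$,
\[
\sum_{v\in S'_n}d_v|\ell_v|\geq cH_n,\qquad |w_j(P_n)-1|_v\leq e^{-2c|\ell_v|}\quad(v\in S_n').
\]
Fix an integer $m$ with $c^2\binom m2\geq 1+\log m!$. For $g\in G$ of infinite order, consider
\[
\Delta=\prod_{0\leq i<j<m}(g^j-g^i)=\det(g^{ij})_{0\leq i,j<m}.
\]
This is a nonzero function on $Y$, so $\Delta(P_n)\neq0$ for large $n$. For large $n$ and $v\in S_n'$, each factor has absolute value at most $e^{-c|\ell_v|}$ at $P_n$. At finite places this follows from the ultrametric inequality, and at infinite places from $T_n\to\infty$. At the other places we use that $\Delta$ is a sum of $m!$ terms $\pm g^e$ with $0\leq e\leq m^3$. The product formula gives
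\[
c^2\binom m2H_n\leq m^3h_n(g)+\log m! .
\]
Hence $\|g\|\geq m^{-3}$, and this bound does not depend on $g$. The image of $G$ is a lattice in its real span. By Dirichlet's theorem, it has nonzero points arbitrarily close to the line through $\iota_\ell\theta_a$. This contradicts \eqref{null} and proves \eqref{tail}.

Since $\td U=\dim Y$, each $z_j$ is algebraic over the field generated by a basis $(f_i)$ of $U$. Genericity therefore gives $H_n\leq C(1+\sum h_n(f_i))$. By \eqref{tail}, $h_n(f_i)\leq\epsilon H_n+O_\epsilon(1)$ for every $\epsilon>0$. So $H_n$ is bounded. The sums $\sum_{v\mid\infty}d_v|\ell_v|$ are then bounded, so no mass of $\mu_n$ escapes from $Y(\C)$. Now \eqref{limit} follows from \eqref{tail} along any subsequence for which $\mu_n$ converges.
\end{proof}

We next quote two results. The first is due to Amoroso and David \cite{AD1,AD2}; see \cite{AV} for explicit constants.

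\begin{theorem}\label{AD}
For each $m$ there are $c,\kappa>0$ with the following properties.
\begin{enumerate}
\item[(i)] If $\alpha_1,\dots,\alpha_m$ are multiplicatively independent and generate a number field of degree $d$, then $\prod h(\alpha_i)\geq c\,d^{-1}(\log 3d)^{-\kappa}$.
\item[(ii)] Let $Z\subsetneq\G^m$ be defined and irreducible over $\Q$, and contained in no proper algebraic subgroup. Let $\omega$ be the least degree of a nonzero polynomial over $\Q$ vanishing on $Z$. Then the points of height less than $c\,\omega^{-1}(\log3\omega)^{-\kappa}$ are not Zariski dense in $Z$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Ax \cite{Ax}]\label{ax}
Let $y_1,\dots,y_e$ be holomorphic functions on a connected complex manifold which are $\Q$-linearly independent modulo constants. Then the transcendence degree of $\C(y_1,\dots,y_e,\exp y_1,\dots,\exp y_e)$ over $\C$ is at least $e$ plus the generic rank of the Jacobian of $(y_1,\dots,y_e)$.
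\end{theorem}

Part (i) of the next lemma is a Bogomolov property modulo subgroups, in the spirit of \cite{H1}. Ax's theorem plays a role in part (ii) similar to its role in \cite{H2}.

\begin{lemma}\label{kernel}
Let $(P_n)$ be generic in $Y$ and let $U\subset W$ be a subspace. Suppose that $h_n$ converges on $U_\R$ to a finite seminorm with kernel $\Lambda$.
\begin{enumerate}
\item[(i)] $\dim\Lambda\leq\td U$.
\item[(ii)] Suppose $\td U=\dim Y$, and let $\chi_1,\dots,\chi_l$ be a basis of $\Lambda$. Then the forms $d\log\chi_i$ are $\C$-linearly independent at every smooth point of $Y(\C)$ outside an algebraic subset of smaller dimension.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $l=\dim\Lambda$ and $r=\td U$.

(i) Suppose $l>r$. Order the basis $f_1,\dots,f_m$ of $U$ so that $\Lambda$ has a basis of the form $f_i-\sum_{j>l}\lambda_{ij}f_j$, $i\leq l$. Let $Q$ be a large integer and $b_{ij}=\lfloor Q\lambda_{ij}\rfloor$. The constants below do not depend on $Q$. Define an isogeny $\psi:y\mapsto x$ of $\G^m$ by
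\[
x_i=y_i\prod_{j>l}y_j^{b_{ij}}\quad(i\leq l),\qquad x_j=y_j^Q\quad(j>l).
\]
Choose a preimage under $\psi$ of each $\pi_U(P_n)$. Its coordinates have heights $h_n(f_i-\sum_j b_{ij}f_j/Q)$ and $h_n(f_j)/Q$, which are $O(1/Q)$ for large $n$.

Let $Y_U$ be the Zariski closure of $\pi_U(Y)$. Some $\Q$-irreducible component $Z$ of $\psi^{-1}(Y_U)$ contains infinitely many of the chosen preimages. They are dense in $Z$ by genericity. We have $\dim Z=r<m$ and $\psi(Z)=Y_U$. Since the $f_i$ are independent, $Z$ lies in no proper algebraic subgroup.

A monomial in $y$ of degree at most $E$ in each variable can be written as $x^\alpha\prod_{j>l}y_j^{c_j}$, with $\alpha\in\mathbb Z^m$ of size $O(E)$ and $0\leq c_j<Q$. These $x^\alpha$ span a $\Q$-space of functions on $Y_U$ of dimension $O(E^r)$. So our $(E+1)^m$ monomials span a space of dimension $O(Q^{m-l}E^r)$ on $Z$. It follows that
\[
\omega=O\big(Q^{(m-l)/(m-r)}\big).
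\]
The exponent is less than $1$, which contradicts Theorem \ref{AD}(ii) for large $Q$.

(ii) Fix a component of $Y(\C)$, and let $\rho$ be the generic rank of the forms $d\log\chi_i$ on it. Choose a smooth point $x$ at which this rank is attained and at which, for each of the countably many subspaces $U'\subset U$, the map $\pi_{U'}$ has rank $\td U'$. Let $Z$ be the germ at $x$ of the common level set of branches of the $\log\chi_i$. It is a manifold of dimension $r-\rho$.

Let $U'$ consist of the $f\in U$ with $d\log f=0$ on $Z$, and put $l'=\dim(\Lambda\cap U'_\R)$. Take units $g_1,\dots,g_e$ representing a basis of $U/U'$, and put $y_i=\log g_i|_Z$. The $y_i$ are $\Q$-independent modulo constants. Their Jacobian has rank $r-\rho$, since $\pi_U$ is an immersion at $x$. They generate a field of transcendence degree at most
\[
\dim U_\R/(\Lambda+U'_\R)=e-l+l'.
\]
As $Z$ lies in a fiber of $\pi_{U'}$, the $g_i|_Z$ generate a field of transcendence degree at most $r-\td U'$. Theorem \ref{ax} gives
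\[
(e-l+l')+(r-\td U')\geq e+r-\rho .
\]
By (i) applied to $U'$ we have $l'\leq\td U'$, and so $\rho\geq l$.
\end{proof}

The last lemma is an application of the box principle.

\begin{lemma}\label{thin}
Let $(P_n)$ be generic in $Y$ and of bounded height, with $r=\dim Y\geq 1$, and suppose $\mu_n\to\mu$. Then $\mu$ gives mass zero to every locally closed complex submanifold of $\C^N$ of dimension less than $r$.
\end{lemma}

\begin{proof}
It is enough to treat $\varphi(\mathbb D)$, where $\mathbb D$ is the closed unit polydisc in $\C^{r-1}$ and $\varphi$ is holomorphic near $4\mathbb D$. We may assume that $z_1,\dots,z_r$ are algebraically independent on $Y$. Fix a large integer $T$, and let $E$ be large in terms of $T$.

Consider the polynomials $R(z_1,\dots,z_r)$ of degree at most $E$ in each variable, with integer coefficients in $[0,2^E]$. There are more than $2^{E^{r+1}}$ of them. They satisfy $|R\circ\varphi|\leq e^{CE}$ on $4\mathbb D$, with $C$ independent of $T$ and $E$. Record the Taylor coefficients of $R\circ\varphi$ of order less than $TE$ to within $e^{-TE}$. There are only $\exp(O_T(E^r))$ possible records, so two polynomials have the same one. By Cauchy's estimates, their difference $R\neq0$ satisfies
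\[
|R|\leq 2(TE)^{r-1}e^{-TE}+2^re^{CE}2^{-TE}<e^{(C-T/2)E}\quad\text{on }\varphi(\mathbb D).
\]
The last bound persists on an open neighborhood $O$ of $\varphi(\mathbb D)$.

For large $n$ we have $R(P_n)\neq0$ and $h(R(P_n))\leq C'E$, with $C'$ independent of $T$ and $E$. The product formula gives $\mu_n(O)(T/2-C)\leq C'$. Hence $\mu(\varphi(\mathbb D))\leq C'/(T/2-C)$, and we let $T\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{degree}}\label{sdeg}

In this section we allow disconnected manifolds, whose trace field is the compositum of those of the components. Fix $M$ and $k\geq1$ of its cusps. Take a geometric ideal triangulation of $M$ with $N$ tetrahedra, some of which may be flat. Let $X\subset\mathcal T^N$ be the algebraic set defined over $\Q$ by the gluing equations and the completeness of the other cusps. Let $c\in X$ be the complete structure. The holonomies $M_i,L_i$ of the meridians and longitudes are, up to sign, monomials in the $z_j$ and $1-z_j$. We use the following standard facts \cite{T,NZ,PP,NY}.\footnote{Near $c$, the reduced variety $X$ is Thurston's deformation space, the shapes being cross-ratios of fixed points of peripheral subgroups. This also explains the comparison of degrees in (b). The shapes lie in an extension of bounded degree of the trace field, and the field they generate contains the invariant trace field.}

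\begin{enumerate}
\item[(a)] The point $c$ is smooth, and the $u_i=\log M_i$ are local coordinates centered at $c$. We have $v_i=\log L_i=u_i\tau_i(u)$ with $\tau_i(0)\notin\R$.
\item[(b)] For long slopes $s_i=p_i/q_i$, the structure of $M(s)$ is given by a point $P_s\in X(\Qb)$ with $p_iu_i+q_iv_i=2\pi\sqrt{-1}$. It tends to $c$ as $\min|s_i|\to\infty$. At $P_s$ we have $M_i=t_i^{-q_i}$ and $L_i=t_i^{p_i}$, with $|t_i|\neq1$. The ratio of $d(M(s))$ to $[\Q(P_s):\Q]$ lies between two positive constants.
\item[(c)] With $\mathbf 1=(1,\dots,1)$, we have $\xi_{\mathbf 1}(P_s)=\beta(M(s))\in\B$. Near $c$,
\[
D_{\mathbf 1}=\operatorname{vol}(M)-\tfrac14\sum|\operatorname{Im}\tau_i(0)|\,|u_i|^2+O(|u|^4),
\]
so $D_{\mathbf 1}$ has a strict local maximum at $c$.
\item[(d)] For long slopes, $s\mapsto M(s)$ has fibers of bounded size. Indeed an isometry preserves the union of the short cores, and $M$ has a finite mapping class group.
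\item[(e)] (J\o rgensen--Thurston.) Assign any threshold to each hyperbolic $3$-manifold. Then the manifolds of volume at most $V$ are all obtained from finitely many such manifolds by filling some of their cusps, possibly none, along slopes longer than the assigned threshold.
\end{enumerate}

We also recall that $dD(z)=\log|z|\,d\arg(1-z)-\log|1-z|\,d\arg z$. Consequently, on any $Y$,
\begin{equation}\label{dD}
\theta_a=\sum f_i\wedge g_i\quad\Longrightarrow\quad dD_a=\sum\big(\log|f_i|\,d\arg g_i-\log|g_i|\,d\arg f_i\big).
\end{equation}
In particular, if $\theta_a\in\bigwedge^2U_\R$, then $D_a$ is constant on every irreducible component of a fiber of $\pi_U$.

\begin{proof}[Proof of Theorem \ref{degree}]
Exhaust $\mathrm{PGL}_2(\Q)$ by increasing finite sets $F_n$. If the theorem is false, there is for each $n$ a vector of slopes $s^{(n)}$, with all $|s^{(n)}_i|\geq n$, for which the conclusion fails with $C=n$ and $F=F_n$. So it suffices to find one $C$ and one $F$ which work along a subsequence. We drop the index $n$ from the slopes. We may assume that the points $P_n=P_s$ are generic in some $Y\subset X$. Then $c\in Y(\C)$ and $r=\dim Y\geq1$.

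\smallskip
\emph{Step 1: the heights are bounded.} This is the main theorem of \cite{J2}, and we recover it as follows. Let $U=U(\Q\mathbf 1)$. By (c) and \eqref{dD}, the point $c$ is isolated in its fiber under $\pi_U$. So $\td U=r$, and Lemma \ref{runge} applies. By (b),
\begin{equation}\label{small}
h(t_i)=O(1/|s_i|).
\end{equation}

\emph{Step 2: the choice of $I$.} In the coordinates $u$, the tangent cone of $Y(\C)$ at $c$ has dimension $r$. Choose $I$ with $|I|=r$ such that this cone projects dominantly to $\C^I$. Let $U_i\subset W$ be the span of $M_i$ and $L_i$. If $\prod_{i\in I}M_i^{a_i}L_i^{b_i}=1$ on $Y$, then $\sum_{i\in I}(a_i+b_i\tau_i(0))u_i$ vanishes on the tangent cone. By (a), all $a_i$ and $b_i$ are zero. So the $U_i$ with $i\in I$ are planes, and their sum $U_I$ is direct.

Let $R_n\subset W$ be the kernel of the evaluation map $W\to\Qb^*\otimes\Q$ at $P_n$. Pass to a subsequence along which $h_n$ converges on $W_\R$ and $R_n\otimes\R$ converges in a Grassmannian. The limit subspace lies in the kernel of the limit seminorm. By Lemma \ref{kernel}(i), $\dim R_n\leq r$.

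Now $R_n$ contains $\gamma_j=M_j^{p_j}L_j^{q_j}$ for every $j$. The $\gamma_i$ with $i\in I$ are independent, so they form a basis of $R_n$. The image of $U_I$ under evaluation therefore has dimension $r$. It is spanned by the $t_i$ with $i\in I$, and so these are multiplicatively independent.

\smallskip
\emph{Step 3: the other slopes.} Fix $j$. A relation $M_j^aL_j^b=1$ on $Y$ would force $(a,b)$ to be proportional to $(p_j,q_j)$ for all $n$, since $|t_j|\neq1$. Hence $U_j$ is a plane. The vectors $\gamma_j\in R_n\subset U_I$ take infinitely many directions, so $U_j\subset U_I$.

For $i\in I$, let $\phi_{ij}:U_j\to U_i$ be the projection. It does not depend on $n$, and $\phi_{ij}(\gamma_j)\in\Q\gamma_i$. If $\phi_{ij}$ had rank one, then for each $n$ either $\gamma_j$ would span its kernel or $\gamma_i$ would span its image. This is impossible, because $|s_i|,|s_j|\to\infty$. So each $\phi_{ij}$ is zero or invertible. Let $F$ consist of the inverses of the nonzero $\phi_{ij}$, written in the bases $(M_i,L_i)$ and $(M_j,L_j)$. Then $s_j\in Fs_i$ whenever $\phi_{ij}\neq0$. Evaluating the inclusion $U_j\subset\bigoplus_{\phi_{ij}\neq0}U_i$ at $P_n$ completes the proof of (i).

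\smallskip
\emph{Step 4: the degree.} For the lower bound we compare upper and lower bounds for heights, as in \cite{BMZ}. Each $t_i$ lies in $\Q(P_n)$, since $p_i$ and $q_i$ are coprime. With $d=[\Q(P_n):\Q]$, Theorem \ref{AD}(i) and \eqref{small} give $\Pi=O(d(\log 3d)^\kappa)$. By (b), this is the lower bound in (ii).

For the upper bound, let $Z_n\subset Y$ be defined by $\gamma_i=1$ for $i\in I$. Every $\gamma_j$ is a rational combination of these $\gamma_i$ in $W$, and so takes finitely many values on $Z_n$. Hence, near $P_n$, all $k$ equations $p_ju_j+q_jv_j=2\pi\sqrt{-1}$ hold on $Z_n$. Divide the $j$th equation by $|s_j|$. The Jacobian at $P_n$ then differs by $o(1)$ from the diagonal matrix with entries $(p_j+q_j\tau_j(0))/|s_j|$, and these are bounded away from zero. So $P_n$ is isolated in $Z_n$, and so are its conjugates. By B\'ezout's theorem, $Z_n$ has $O(\Pi)$ isolated points. Thus $d=O(\Pi)$.
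\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
For fixed $k\geq 1$ and $C$, the number of $k$-tuples of slopes with all $|s_i|\geq C$ and $\prod|s_i|\leq T$ has order $T^2(\log T)^{k-1}$ as $T\to\infty$.

(i) By (e), it suffices for the upper bound to count the long fillings of one $M$. If $d(M(s))\leq d$, then $\Pi=O(d(\log 3d)^C)$. The slopes indexed by $I$ determine the others up to boundedly many choices, and the upper bound follows. For the lower bound, note that $d(M(s))\leq C\prod_{i=1}^k|s_i|$ and that filling decreases volume, and apply (d).

(ii) Fix one manifold $M'$ of volume at most $V$ with trace field $K$, and let $M''$ be any other. By (e), $M'\sqcup M''=M(s)$ with $M$ in a finite list, and with $s$ long enough for Theorem \ref{degree} and (d) to apply to $M$ and to its components. By (d), the slopes which produce $M'$ have boundedly many possibilities.

Let $I$ and $I'$ be the index sets given by Theorem \ref{degree} for $M'\sqcup M''$ and for $M'$. The matrix expressing $(t_j)_{j\in I'}$ in terms of $(t_i)_{i\in I}$ has rank $|I'|$. A nonzero term in a nonzero maximal minor gives an injection $e:I'\to I$ with $s_j\in Fs_{e(j)}$. So the slopes indexed by $e(I')$ have boundedly many possibilities. Slopes related by $F$ have comparable sizes, so $\prod_{i\in e(I')}|s_i|$ is at least a constant times $d$. But $\prod_{i\in I}|s_i|=O(d(\log 3d)^C)$. Hence $\prod_{i\in I\setminus e(I')}|s_i|=O((\log3d)^C)$, and the number of possible $s$ is bounded by a constant times a power of $\log 3d$.
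\end{proof}

\section{Proof of Theorems \ref{closed} and \ref{bloch}}\label{sbloch}

Both theorems come from the following statement about the values of $D$ on Galois orbits. Recall that $D$ is bounded and real analytic on $\C\setminus\{0,1\}$.

\begin{proposition}\label{spread}
Let $(P_n)$ be generic in $Y$, and let $A\subset\Q^N$ be a subspace such that $\xi_b(P_n)\in\B$ for all $b\in A$ and all $n$. Let $a\in A\otimes\R$ satisfy $\theta_a\neq0$. Then, along a subsequence, $(D_a)_*\mu_n$ converges to a measure on $\R$ which is not carried by a countable set.
\end{proposition}

\begin{proof}
We use induction on $r=\dim Y$. If $r=0$, then $\theta_b=0$ for all $b\in A$ and there is nothing to prove. Put $U=U(A)$.

\smallskip
\emph{Case 1: $\td U<r$.} Let $Z_n$ be an irreducible component over $\Qb$ of a fiber of $\pi_U$, containing $P_n$. It has positive dimension, so some coordinate $z_j$ is nonconstant on it. This coordinate omits only boundedly many values on $Z_n$. Indeed, embed $\mathcal T^N$ as a closed affine variety. The $Z_n$ have bounded degree, so each contains a curve of bounded degree on which $z_j$ is nonconstant. Any omitted value is the limit of $z_j$ along one of the branches of this curve at infinity.

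After passing to a subsequence, we thus find a fixed $j$, a fixed integer $e$, and points $P'_n\in Z_n(\Qb)$ with $z_j(P'_n)=e$. We may assume that $(P_n')$ is generic in some $Y'\subset Y\cap\{z_j=e\}$, and then $\dim Y'<r$. We have $\pi_U(P'_n)=\pi_U(P_n)$. Hence $\xi_b(P'_n)\in\B$ for $b\in A$. By the genericity of $(P_n)$, restriction to $Y'$ is injective on $U$, so $\theta_a$ remains nonzero on $Y'$. Finally $D_a(\sigma P'_n)=D_a(\sigma P_n)$ for all $\sigma$, by \eqref{dD} on $\sigma Z_n$. The induction hypothesis applies.

\smallskip
\emph{Case 2: $\td U=r$.} Take the subsequence and the measure $\mu$ of Lemma \ref{runge}. By \eqref{limit}, the kernel of $\lim h_n$ on $U_\R$ is
\[
\Lambda=\{f\in U_\R:\ \log|f|=0\text{ on }\supp\mu\}.
\]
Let $\chi_1,\dots,\chi_l$ be a basis of $\Lambda$. For $x\in Y(\C)$, let $\ell_x$ be the functional $f\mapsto\log|f(x)|$ on $U_\R$. Since $\theta_a$ evaluates to zero at $P_n$, we have $\theta_a(\ell_x,\ell_{x'})=0$ for any two conjugates $x,x'$ of $P_n$. By continuity the same holds for $x,x'\in\supp\mu$. These $\ell_x$ span the annihilator of $\Lambda$. Therefore
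\[
\theta_a=\sum_{i=1}^l\chi_i\wedge g_i\qquad\text{for some }g_i\in U_\R .
\]

The $2$-form $\sum d\log\chi_i\wedge d\log g_i$ equals $\sum a_j\,d\log z_j\wedge d\log(1-z_j)$, which is zero. If all the $g_i$ were in $\Lambda$, Lemma \ref{kernel}(ii) would force $\theta_a=0$. So some $\log|g_i|$ is nonzero on a set of positive measure. Let $\Omega$ be the open set of smooth points at which the $d\log\chi_i$ are independent and the $\log|g_i|$ are not all zero. By Lemmas \ref{kernel}(ii) and \ref{thin}, $\mu(\Omega)>0$.

Let $x\in\Omega\cap\supp\mu$. Choose holomorphic coordinates $y_1,\dots,y_r$ on a small polydisc centered at $x$, with $\operatorname{Re}y_i=\log|\chi_i|$ for $i\leq l$. In this polydisc, $\mu$ is carried by
\[
\Sigma=\{\operatorname{Re}y_1=\dots=\operatorname{Re}y_l=0\}.
\]
On $\Sigma$, formula \eqref{dD} becomes
\[
dD_a=-\sum_{i=1}^l\log|g_i|\;d\operatorname{Im}y_i .
\]
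So $D_a|_\Sigma=\Phi(\operatorname{Im}y_1,\dots,\operatorname{Im}y_l)$, where $\Phi$ is real analytic and $d\Phi(0)\neq0$. Thus, near $x$, the function $D_a$ agrees on $\Sigma$ with the holomorphic submersion $\Phi(-\sqrt{-1}\,y_1,\dots,-\sqrt{-1}\,y_l)$. The level sets of this submersion have measure zero by Lemma \ref{thin}.

Countably many such neighborhoods cover $\Omega\cap\supp\mu$. So every level set of $D_a$ meets $\Omega$ in a set of measure zero. Since $\mu(\Omega)>0$, the measure $(D_a)_*\mu=\lim(D_a)_*\mu_n$ is not carried by a countable set.
\end{proof}

The case $\theta_a=0$ is described by the classical rigidity of the dilogarithm.

\begin{lemma}\label{rigid}
If $\theta_a=0$, then $D_a$ is constant on each component of $Y(\C)$. If moreover $a\in\Q^N$, then $\xi_a$ is constant on the algebraic points of each component.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{dD}. For the second, $\xi_a$ takes values in $\B$. If $P,P'$ lie on one component, then so do $\sigma P,\sigma P'$ for each $\sigma$. Now apply \eqref{borel} to $\xi_a(P)-\xi_a(P')$.
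\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
The set $S=\{P:\xi_a(P)=0\}$ is Galois invariant. Let $Y$ be a $\Q$-irreducible component of its Zariski closure. As $Y$ has only countably many closed $\Q$-subvarieties, $S$ contains a sequence which is generic in $Y$. For this sequence every $(D_a)_*\mu_n$ is the point mass at $0$. Proposition \ref{spread}, with $A=\Q a$, gives $\theta_a=0$. Each component of $Y(\C)$ contains a point of $S$, so $Y(\Qb)\subset S$ by Lemma \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bloch}]
Since $[-1]=0$ in $\mathcal P$, every element of $\B_N$ has the form $\xi_{\mathbf 1}(P)$ with $P\in\mathcal T^N(\Qb)$.

Take any sequence of distinct elements $\xi_{\mathbf 1}(P_n)$ of $\B_N$. We may assume that $(P_n)$ is generic in some $Y$. By Lemma \ref{rigid}, $\theta_{\mathbf 1}\neq0$, so Proposition \ref{spread} applies. Along a subsequence, the number of values of $D$ on the conjugates of $\xi_{\mathbf 1}(P_n)$ therefore tends to infinity, and the average of $|D|$ has a positive limit. The first fact proves (i). The second proves (ii), because each individual nonzero element has a positive average by \eqref{borel}.

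Suppose that (iii) fails. Then for each $n$ there are dependent elements $\eta_{n,1},\dots,\eta_{n,m}\in\B_N$ with no nontrivial integer relation of size at most $n$. Represent them together by a point $P_n\in\mathcal T^{Nm}(\Qb)$. We may assume that $(P_n)$ is generic in some $Y$. Let $A\cong\Q^m$ be the space of vectors which are constant on each of the $m$ blocks of coordinates. Let $a_n\in A\otimes\R$ be a relation scaled to length one, and assume $a_n\to a$. Then
\[
D_a(\sigma P_n)=D_{a-a_n}(\sigma P_n)\longrightarrow0
\]
uniformly in $\sigma$. Proposition \ref{spread} gives $\theta_a=0$. By Lemma \ref{rigid}, $D_a$ takes finitely many values on $Y(\C)$. So for large $n$ it vanishes at every $\sigma P_n$, and by \eqref{borel} the vector $a$ is a relation among the $\eta_{n,i}$ in $\B\otimes\R$. Apply a $\Q$-linear map $\R\to\Q$ which does not kill all the coordinates of $a$. We obtain a single nontrivial rational relation valid for all large $n$, a contradiction.
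\end{proof}

\begin{proof}[Proof of Corollary \ref{invariant}]
By (e), it suffices to treat the long fillings of one $M$. We use the notation of Section \ref{sdeg}. By Theorem \ref{closed} in $2N$ variables, the sets
\[
X_s=\{P\in X(\Qb):\ \xi_{\mathbf 1}(P)=\xi_{\mathbf 1}(P_s)\}
\]
are fibers of one algebraic subset of $X\times X$. So the number of their isolated points is bounded by some $C$.

We claim that $P_s$ is isolated in $X_s$. By (c), there is a small closed ball around $c$ in $X(\C)$ on whose boundary $D_{\mathbf 1}<D_{\mathbf 1}(c)$. For long $s$, the point $P_s$ lies in the ball, and $D_{\mathbf 1}(P_s)$ exceeds the maximum on the boundary. As $D_{\mathbf 1}$ is constant on $X_s(\C)$, this set meets the open ball in a compact analytic set. Such a set is finite, which proves the claim.

If $\sigma$ fixes $\beta(M(s))$, then it preserves $X_s$, and so $\sigma P_s$ is an isolated point of $X_s$. Hence $[\Q(P_s):\Q]$ is at most $C$ times the number of conjugates of $\beta(M(s))$. With (b), this proves (i).

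The point $P_s$ determines $s$, since $|t_i|\neq 1$. So the claim also shows that at most $C$ long fillings share a Bloch invariant. All these invariants lie in $\B_N$. In a subspace of dimension $m$, choose a maximal independent set of elements of $\B_N$. By Theorem \ref{bloch}(iii), every other element of $\B_N$ in the subspace is a combination of them with rational coefficients of bounded height. There are boundedly many such combinations, and (ii) follows.
\end{proof}

\end{document}
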